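\documentclass[reqno,10pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\Fk}{\mathbf{k}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\spp}{\mathsf{p}}
\newcommand{\sff}{\mathsf{f}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Sharp tail and global stability of plane Couette flow]{Plane Couette flow for the Boltzmann equation:\\ sharp velocity tail and global stability}
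\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a gas of cutoff Maxwell molecules between two diffusely reflecting plates of unit temperature that slide with velocities $(\pm\al,0,0)$. For small $\al$, Duan, Liu and Yang constructed a steady flow with polynomial velocity bounds and proved its stability under small bounded perturbations. We remove the smallness of the perturbation. Every planar initial datum with the same mass and with finite energy and entropy gives rise to a global solution which converges to the steady flow in $L^1$, at an exponential rate independent of the datum. The convergence holds for all solutions obeying the natural a priori estimates, so the steady flow is unique in the large. We also determine its tail. It is Gaussian with temperature at most $1+(1+o(1))\al^2/(2\log(1/\al))$, and this value is exact for non-degenerate angular kernels.
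\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A gas between two parallel plates in relative motion is among the simplest systems kept out of equilibrium by their boundary. For the Boltzmann equation, such steady flows were constructed at small Knudsen number by Esposito-Lebowitz-Marra \cite{ELM}; see also \cite{DLSY}. At a fixed Knudsen number, Duan-Liu-Yang \cite{DLY} obtained a steady flow for Maxwell molecules and small shear rate. They proved polynomial velocity bounds and exponential stability under small planar perturbations. Recently Chang-Zhong \cite{CZ} covered hard and soft potentials, non-isothermal plates and small three-dimensional perturbations, and bounded the steady flow by $Ce^{-|v|^2/4}$.

These stability theorems are local. So are those for non-isothermal walls in \cite{EGKM} and in \cite{DHWZ}, where the perturbation may have large amplitude but is small in $L^p$. For large data, renormalized solutions exist \cite{DL89,Mi}, and Arkeryd-Nouri \cite{AN97} proved convergence, without a rate, when the wall is isothermal and at rest. Steady solutions in a slab exist for large boundary data \cite{AN00}, but the construction gives no uniqueness. In one space dimension we also mention the weak solutions of \cite{Cer} and the large strong solutions of \cite{BCP,Wy}; the latter require a kernel that vanishes for small relative velocities.

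In this paper we show that the flow of \cite{DLY} attracts solutions of arbitrary size exponentially fast, and we find the best Gaussian weight that it admits. Let $\Omega=(-1,1)$, $v=(v_x,v_y,v_z)\in\R^3$ and $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$. The steady problem is
\begin{equation}\label{st}
v_y\pa_yF=Q(F,F),\qquad \int_\Omega\int_{\R^3}F\,dvdy=2,
\end{equation}
with the diffuse reflection condition
\begin{equation}\label{bc}
F(\pm1,v)|_{v_y\lessgtr0}=j_\pm M_\pm(v),\qquad j_\pm=\int_{v_y\gtrless0}F(\pm1,v)|v_y|\,dv,
\end{equation}
where $M_\pm=\sqrt{2\pi}\,\mu(v_x\mp\al,v_y,v_z)$. The collision operator is
$$
Q(F,F)=\int_{\R^3}\int_{\mathbb S^2}B_0(\cos\theta)\,(F'F'_*-FF_*)\,d\omega dv_*,
$$
with $v'=v+[(v_*-v)\cdot\omega]\omega$, $v_*'=v+v_*-v'$ and $\cos\theta=\omega\cdot(v-v_*)/|v-v_*|$. As in \cite{DLY}, we assume
\begin{equation}\label{cut}
0\le B_0(\cos\theta)\le C|\cos\theta|,\qquad \nu_0:=\int_{\mathbb S^2}B_0\,d\omega>0.
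\end{equation}
Any fixed Knudsen number can be absorbed in $B_0$. The time-dependent problem is
\begin{equation}\label{ust}
\pa_tF+v_y\pa_yF=Q(F,F),\qquad F|_{t=0}=F_0\ge0,\qquad \iint F_0\,dvdy=2,
\end{equation}
again with \eqref{bc}.

We use Theorems 1.1 and 1.2 of \cite{DLY} in the following form, obtained by undoing the change of variable $v_x\mapsto v_x-\al y$ made there. Let $w_q=(1+|v|^2)^q$. There are $q\ge4$ and $\al_0,\ep_0,\la_0,C>0$ such that for $0<\al<\al_0$ the problem \eqref{st}, \eqref{bc} has a solution $G\ge0$ with
\begin{equation}\label{G}
\|w_q(G-\mu)\|_{L^\infty}\le C\al .
\end{equation}
Moreover, if $\|w_q(F_0-G)\|_{L^\infty}\le\ep_0$, then \eqref{ust} has a solution with
\begin{equation}\label{loc}
\|w_q(F(t)-G)\|_{L^\infty}\le Ce^{-\la_0t}\|w_q(F_0-G)\|_{L^\infty}.
\end{equation}

Our first result concerns the steady problem. Define the tail temperature of $G$ and the relative entropy by
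$$
\Theta_\al=\inf\big\{\Theta>0:\ e^{|v|^2/(2\Theta)}G\in L^\infty(\Omega\times\R^3)\big\},\qquad
H(F)=\iint F\log\frac F\mu\,dvdy.
$$

\begin{theorem}\label{th1}
Assume \eqref{cut}.
\begin{itemize}
\item[(i)] For every $p\in(0,1)$ and all sufficiently small $\al>0$,
\begin{equation}\label{up}
G(y,v)\le C(1+|v|)\exp\Big(\frac{\al^2|v|^2}{4p\log(1/\al)}\Big)\mu(v).
\end{equation}
If in addition $B_0\ge c|\cos\theta|$ for some $c>0$, then
\begin{equation}\label{tail}
\Theta_\al=1+(1+o(1))\frac{\al^2}{2\log(1/\al)}\qquad\text{as }\al\to0.
\end{equation}
\item[(ii)] There is $\al_1>0$ such that for $0<\al\le\al_1$, $G$ is the only nonnegative mild solution of \eqref{st}, \eqref{bc} with $H(F)<\infty$ and $\int F\,dv\in L^\infty(\Omega)$.
\end{itemize}
\end{theorem}

\begin{remark}
The bound of \cite{CZ} reads $\Theta_\al\le2$. By \eqref{tail}, the tail is strictly hotter than the plates. To leading order the excess depends neither on the kernel nor on the Knudsen number, and it is not given by a power series in $\al$. In (ii), no closeness to $\mu$ and no restriction on the size of $F$ is assumed.
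\end{remark}

To treat \eqref{ust} for large data we specify the class of solutions. Put $\CD=\pa_t+v_y\pa_y$. A \emph{mild solution} is a function $0\le F\in C([0,\infty);L^1)$ of mass $2$ with the following properties. On almost every characteristic, stopped at any finite time and taken with its endpoints, the gain and loss terms are integrable, $F$ is absolutely continuous, and $\CD F=Q(F,F)$. The fluxes $j_\pm(t)$ belong to $L^1_{loc}[0,\infty)$, and \eqref{bc} holds. We write
$$
\rho=\int F\,dv,\qquad \sm=\int v_yF\,dv,\qquad j=j_++j_-,\qquad J(t)=\int_0^tj\,ds .
$$
The entropy production in the bulk and the Darroz\`es-Guiraud information on the plates are
\begin{gather*}
D=\iint\sd\,dvdy,\qquad \sd=\frac14\iint B_0(F'F_*'-FF_*)\log\frac{F'F_*'}{FF_*}\,d\omega dv_*,\\
E=E_++E_-,\qquad E_\pm=\int_{v_y\gtrless0}F(t,\pm1,v)\log\frac{F(t,\pm1,v)}{j_\pm M_\pm}\,|v_y|\,dv\ge0 .
\end{gather*}

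\begin{definition}\label{def}
A mild solution is \emph{dissipative with constant $A\ge1$} if the following hold.
\begin{itemize}
\item[(a)] With $F$ extended by zero to $y\notin\Omega$, there are locally finite measures $\spp\ge\int v_y^2F\,dv$ and $\sff$, carried by $\{|y|\le1\}$ and $\{|y|=1\}$ respectively, such that
$$
\pa_t\rho+\pa_y\sm=0,\qquad \pa_t\sm+\pa_y\spp=\sff\qquad\text{in the sense of distributions on }(0,\infty)\times\R .
$$
We set $\Pi(I)=(\spp+|\sff|)(I\times\R)$ and $\Pi(t)=\Pi((0,t))$.
\item[(b)] For all $t\ge0$,
\begin{equation}\label{dis}
H(F(t))+\int_0^t\Big(D+\frac E2\Big)ds\le A+2\al^2J(t),\quad \Pi(t)\le A+14J(t),\quad J(t)\le A(1+t).
\end{equation}
\end{itemize}
\end{definition}

Here $\spp$ is the normal pressure and $\sff$ is the force exerted by the plates. The bounds \eqref{dis} are a priori estimates that come from the $H$-theorem and the momentum balance. Their constants leave room for a passage to the limit. Our second result is the global stability of $G$.

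\begin{theorem}\label{th2}
Assume \eqref{cut}. There are $\al_1,\la,C>0$, depending only on $B_0$, such that for $0<\al\le\al_1$ the following hold.
\begin{itemize}
\item[(i)] If $H(F_0)<\infty$, then \eqref{ust} has a global dissipative solution with $A=C(1+H(F_0))$. Every mild solution with this datum whose density is bounded on bounded time intervals is dissipative with the same constant.
\item[(ii)] Every dissipative solution with constant $A$ satisfies
\begin{equation}\label{decay}
\|F(t)-G\|_{L^1}\le C_Ae^{-\la t}\|F_0-G\|_{L^1},\qquad t\ge0,
\end{equation}
where $C_A$ depends only on $A$ and $B_0$.
\end{itemize}
\end{theorem}

\begin{remark}
The condition $H(F_0)<\infty$ means that energy and entropy are finite. The datum may be unbounded and may contain vacuum, and no collisions are truncated. The constant in \eqref{decay} cannot be independent of the datum; see Remark \ref{cold}. The shear rate remains small in both theorems. For large data we do not prove that the solution of \eqref{ust} is unique or bounded.
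\end{remark}

We now describe the proofs. The constant in \eqref{tail} comes from an optimization. Two particles from opposite plates can produce a particle of large speed $r$, almost parallel to the plates, at which $G/\mu$ is about $e^{\al r}$. Such particles pool their energies in further collisions, each of which costs a factor of about $1/r$. With $N$ of them we reach $|v|^2=Nr^2$ and $G/\mu\approx(e^{\al r}/r)^N$. The best choice is $r\approx2\al^{-1}\log(1/\al)$, and a barrier argument shows that no other history does better.

The proof of \eqref{decay} has two parts.
\begin{itemize}
\item \emph{Stability in $L^1$.} A perturbation $f=F-G$ that is small in $L^1$ may be so concentrated that $Q(f,f)$ is not known to be integrable. We split $f=R+S$, where $R$ is generated by the collisions of $f$ with $G$. The collisions of $f$ with itself enter only the equation for $S$. We estimate only the negative part of $S$, and recover the positive part from the conservation of mass. The remaining quadratic terms are small because a particle scattered out of $f$ rarely meets $f$ again (Lemma \ref{key}). This rests on a translated form of the interaction estimate of Bony \cite{Bo} and Cercignani \cite{Cer}.
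\item \emph{Entering a neighborhood of $G$.} The plates supply relative entropy at the rate $\al^2j$, so $H$ is not monotone. Moreover the gas may be almost at rest, with $j$ very small. We therefore compare the entropy production with the flux, and select a time interval on which their ratio is small. There the Maxwellian beams emitted by the plates cross the whole slab almost unchanged (Lemma \ref{beam}). This forces $F$ to be close to $\mu$.
\end{itemize}

The paper is organized as follows. Sections \ref{s2} and \ref{s3} contain estimates on the collision operator and along characteristics. Theorem \ref{th1}(i) is proved in Section \ref{s4}, and Theorem \ref{th2}(i) in Section \ref{s5}. Section \ref{s6} establishes stability in $L^1$, and Section \ref{s7} completes both proofs. The appendix justifies the balance laws.

\smallskip
\noindent{\it Notations.} We write $\|\cdot\|$ for the norm of $L^1(\Omega\times\R^3)$, $[g]=\iint g\,dvdy$, $\rho_g=\int g\,dv$, $g^\pm=\max(\pm g,0)$ and $\jb v=(1+|v|^2)^{1/2}$. We often write $\xi=v_y$ and $\bar v=(v_x,v_z)$. A line of slope $\xi$ is a curve $s\mapsto(t+s,y+s\xi)$, and integrals along it are taken in $s$. Constants $C,c>0$ depend only on $B_0$ and on their subscripts. In particular they are uniform for small $\al$.

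\section{Basic estimates}\label{s2}

We use the representation $v',v_*'=\frac12(v+v_*\pm|v-v_*|\si)$. Since $d\si=4|\cos\theta|d\omega$,
$$
Q(F,F)=Q^+(F,F)-\nu_0\rho F,\qquad Q^+(f,g)=\iint b\,f'g_*'\,d\si dv_* ,
$$
where $b=b(\si\cdot\frac{v-v_*}{|v-v_*|})$ is bounded and $\int b\,d\si=\nu_0$. We replace $b$ by its even part, which leaves $Q(F,F)$ unchanged and makes $Q^+$ symmetric. The extra hypothesis in Theorem \ref{th1}(i) gives $\inf b>0$. We take $\al$ so small that $\nu_G:=\nu_0\rho_G$ lies between $\nu_0/2$ and $2\nu_0$. Put
$$
Kg=2Q^+(G,g)-\nu_0\rho_gG,\qquad K^\sharp g=2Q^+(G,g)+\nu_0\rho_gG,\qquad \psi_a(\xi)=\frac a{(a+|\xi|)^2}.
$$
Then $|Kg|\le K^\sharp|g|$ and $\int Kg\,dv=\nu_G\rho_g$. The last bound in the next lemma is a form of the angular averaging of \cite{BCP}.

\begin{lemma}\label{ker}
We have $Q^+(G,g)=\int\Fk(y,u,v)g(u)\,du$, where $\Fk\ge0$ and, for measurable $Z\subset\R^3$,
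$$
\int_Z\Fk\,dv\le C\min(1,|Z|^{1/2}),\qquad \int_{|v|>|u|+N}\Fk\,dv\le\frac CN,\qquad \int\Fk\,d\bar v\le C\psi_{\jb u}(\xi).
$$
The same holds with $\mu$ in place of $G$.
\end{lemma}

\begin{proof}
The measure $\Fk\,dv$ is the image of $bG(y,v_*)d\si dv_*$ under $v'=u+\frac12(z+|z|\si)$, where $z=v_*-u$. Its mass is $\nu_G$. For fixed $\si$, the map $z\mapsto v'$ is injective off a half-line, with Jacobian $\frac18(1+\si\cdot z/|z|)$. Separating the set where this Jacobian is less than $\eta$ gives the bound $C\eta+C|Z|/\eta$, and hence the first estimate. The second follows from $|v'|\le|u|+|v_*|$.

Since $\si_y$ is uniformly distributed on $[-1,1]$, the marginal in $\xi$ is at most
$$
C\int|u-v_*|^{-1}\one_{|\xi|\le|u|+|v_*|}G(y,v_*)\,dv_* .
$$
The indicator is at most $C\jb{v_*}^2\jb u\psi_{\jb u}(\xi)$, and $\int|u-v_*|^{-1}\jb{v_*}^2G\,dv_*\le C/\jb u$ by \eqref{G}.
\end{proof}

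With $\bar\Fk(u,\xi)=\psi_{\jb u}(\xi)+\psi_1(\xi)$, it follows that
\begin{equation}\label{mar}
\int K^\sharp|g|\,d\bar v\le C\int\bar\Fk(u,\xi)|g(u)|\,du,\qquad \bar\Fk\le\frac2{\jb\xi},\qquad\int\bar\Fk\,d\xi=4 .
\end{equation}
Also, if $g\ge0$ is supported in $|v|\ge N\ge2$, then
\begin{equation}\label{fast}
\|\jb\xi^{-1}Q^+(G,g)\|\le\frac{C\log N}N\|g\| .
\end{equation}

The last inequality of the following lemma goes back to Cercignani \cite{Cer}.

\begin{lemma}\label{ent}
For $F\ge0$ and $N\ge2$,
\begin{gather}
|Q(F,F)|\le\frac CN\rho F+CN\sd,\qquad |Q(F,F)|\le CN\rho F+\frac C{\log N}\sd,\label{Qd}\\
\iint FF_*\min(N^2,|v-v_*|^2)\,dvdv_*\le C\iint FF_*(v_y-v_{*y})^2\,dvdv_*+CN^2\int\sd\,dv.\label{cer}
\end{gather}
\end{lemma}

\begin{proof}
Let $X=F'F_*'/(FF_*)$. For \eqref{Qd}, separate the set $|X-1|\le1/N$, respectively $X\le N$, from its complement. For \eqref{cer}, note that $v_y'-v_{*y}'=|v-v_*|\si_y$ and that $\int b\one_{|\si_y|\ge c}\,d\si\ge\nu_0/2$ for small $c$. So the left side is at most
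$$
C\iiint b\,FF_*\min\big(N^2,(v_y'-v'_{*y})^2\big)\,d\si dvdv_* .
$$
Now use $FF_*\le2F'F_*'+CFF_*(X-1)\log X$, and exchange primed and unprimed variables in the first term.
\end{proof}

We also use the standard inequality
\begin{equation}\label{var}
\int F\varphi\le\int F\log\frac F\pi+a\log\Big(\frac1a\int e^\varphi\pi\Big)\qquad\text{if }\int F=\int\pi=a .
\end{equation}
For functions of mass $2$ it gives $\iint|v_y|F\le H(F)+C$ and $\iint|v|^2F\le4H(F)+C$. The sets $\{H\le N\}$ are weakly compact in $L^1$. Hence $\iint v_y^2F$ has a positive lower bound on each of them.

\section{Estimates along characteristics}\label{s3}

\subsection{The flux on the plates}
Let $0\le\nu\in L^1((0,T)\times\Omega)$ and $0\le h\in L^1((0,T)\times\Omega\times\R^3)$. We call $g\ge0$ a \emph{subsolution} with source $h$ if $\CD g+\nu g\le h$ along almost every characteristic, its total outgoing flux $\jmath_g(t)$ is integrable, and its incoming trace is at most the diffuse reflection of its outgoing trace. Integration over the characteristics gives
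\begin{equation}\label{green}
\|g(t_2)\|+\int_{t_1}^{t_2}\|\nu g\|\,dt\le\|g(t_1)\|+\int_{t_1}^{t_2}\|h\|\,dt .
\end{equation}
Let $\jmath^0$ be the outgoing flux for $\nu=0$, zero inflow, source $h$ and datum $g(0)$. The crossing time of an emitted particle has the probability density $\vartheta(s)=4s^{-3}e^{-2/s^2}$, so $\jmath_g\le\jmath^0+\vartheta*\jmath_g$. See \cite{CZ} for a systematic use of such flux equations. As $\vartheta$ is bounded and $\int_0^T\vartheta<1$,
\begin{equation}\label{flux}
\|\jmath_g\|_{L^r(0,T)}\le C_T\|\jmath^0\|_{L^r(0,T)}\quad(r=1,2),\qquad \|\jmath^0\|_{L^1(0,T)}\le\|g(0)\|+\int_0^T\|h\|\,dt .
\end{equation}
The same contraction shows that $\CD g+\nu g=h$, with diffuse reflection and signed integrable data, has a unique solution with integrable traces. The functions $|g|$ and $g^\pm$ are then subsolutions. We write $g=g^i+g^w$, where $g^i$ solves the problem with zero inflow and $g^w$ is the part emitted by the plates.

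\begin{lemma}\label{L2}
Let $\CD R+\nu R=Kg$ on $(0,T)$, with diffuse reflection and $R(0)=0$. If $\sup_t\|g(t)\|\le\ep$, then $\|\jmath_{|R|}\|_{L^2(0,T)}\le C_T\ep$.
\end{lemma}

\begin{proof}
By \eqref{flux} it suffices to bound $\jmath^0$. A particle created at distance $z$ from a plate reaches it after the time $s=z/|\xi|$, and $\psi_a(z/s)z/s^2=\psi_{z/a}(s)$. By \eqref{mar}, therefore,
$$
\jmath^0(t)\le\int_0^t\Psi(t',t-t')\,dt',
$$
where each $\Psi(t',\cdot)$ is nonincreasing on $(0,\infty)$ and has integral at most $C\ep$. Hence
$$
\int_0^T(\jmath^0)^2dt\le2\iiint_{t'<t''<t<T}\Psi(t',t''-t')\Psi(t'',t-t'')\,dtdt''dt'\le CT\ep^2 .\qedhere
$$
\end{proof}

\subsection{The interaction estimate}
In this subsection $F$ is a nonnegative function in $C([0,\infty);L^1)$, of mass $2$, which satisfies Definition \ref{def}(a). For $s,z\in\R$ set
$$
\CB_{s,z}(t)=\iiint F(t,y,u)F(t+s,y+z,v)(v_y-u_y)^2\,dudvdy,\qquad \CB=\CB_{0,0}.
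$$

\begin{lemma}\label{bony}
Let $I=[t_1,t_2]\subset[1,\infty)$ and $I^*=(t_1-1,t_2+1)$. Uniformly in $s$ and $z$,
\begin{equation}\label{B1}
\int_{I\cap(I-s)}\CB_{s,z}\,dt\le C(1+\Pi(I^*)).
\end{equation}
Moreover,
\begin{equation}\label{B2}
\int_0^t\CB\,ds\le4\Pi(t)+C\Big(1+\sup_{s\le t}H(F(s))\Big).
\end{equation}
\end{lemma}

\begin{proof}
Mollify $\rho,\sm,\spp,\sff$ in $(t,y)$. Give the results the index $1$, and their translates by $(s,z)$ the index $2$. The functional
$$
\mathcal I(t)=\iint_{y<y'}\{\sm_1(y)\rho_2(y')-\rho_1(y)\sm_2(y')\}\,dydy'
$$
satisfies
$$
\mathcal I'=-\int(\spp_1\rho_2-2\sm_1\sm_2+\rho_1\spp_2)\,dy+\iint_{y<y'}\{\sff_1(y)\rho_2(y')-\rho_1(y)\sff_2(y')\}\,dydy' .
$$
The first integral dominates $\CB_{s,z}$ for the mollified $F$. Let $\chi\ge0$ be such that $\chi$ and $\chi_s=\chi(\cdot-s)$ lie in $C_c^1(0,\infty)$. Fatou's lemma gives
$$
\int\chi\CB_{s,z}\,dt\le2\int(\chi+\chi_s)\,d\Pi+2\iint(|\chi'|+|\chi_s'|)|\sm|\,dydt .
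$$
For \eqref{B1}, take $\chi=1$ on $I\cap(I-s)$ and use $|\sm|\le\rho+\spp$. For \eqref{B2}, let $\chi$ increase to $\one_{(0,t)}$.
\end{proof}

The function $\Phi(t,y)=\int_{-1}^y\rho\,dy'$ is continuous and locally in $W^{1,1}$, with $\pa_t\Phi=-\sm$.

\begin{lemma}\label{depth}
For almost every line of slope $\xi$, every segment $\ell$ of it, and every $a\ne\xi$,
$$
\int_\ell\rho\le\frac{2|\Delta_\ell\Phi|}{|\xi-a|}+\frac1{(\xi-a)^2}\int_\ell\int F(u)(u_y-a)^2\,du,
$$
where $\Delta_\ell\Phi$ is the increment of $\Phi$ along $\ell$.
\end{lemma}

\begin{proof}
We have $(\xi-a)\int_\ell\rho=\Delta_\ell\Phi+\int_\ell\int F(u)(u_y-a)\,du$. Now use $2|u_y-a|\le|\xi-a|+(u_y-a)^2/|\xi-a|$.
\end{proof}

\subsection{Persistence of the beams}
Here $F$ is a mild solution of $\CD F=\zeta Q(F,F)$ with \eqref{bc}, where $0\le\zeta(t,y)\le1$, and $D_\zeta=\iint\zeta\sd\,dvdy$. Write $M_\pm=e^{-\xi^2/2}\gamma_\pm(\bar v)$, so that $\gamma_\pm$ are Gaussian probability densities on $\R^2$.

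Fix a time interval $I$. For $t\in I$ and $\xi\neq0$ of either sign, let $\ell_\pm$ be the part in $I\times\overline\Omega$ of the line of slope $\xi$ through $(t,\pm1)$. Define the following functions of $(t,\xi)$:
\begin{gather*}
a_\pm=j_\pm(t)e^{-\xi^2/2},\qquad \de_\pm=\int|F(t,\pm1,v)-a_\pm\gamma_\pm|\,d\bar v,\\
g_\pm=\sup_{(t',y)\in\ell_\pm}\int\min\{|F(t',y,v)-a_\pm\gamma_\pm|,\,a_\pm\gamma_\pm\}\,d\bar v .
\end{gather*}

\begin{lemma}\label{beam}
For all $N\ge2$,
$$
\int_I\int_\R(g_\pm+\de_\pm)|\xi|\,d\xi dt\le C\int_I\Big\{\frac{\CB+j}N+N(D_\zeta+E)\Big\}dt .
$$
\end{lemma}

\begin{proof}
Pinsker's inequality gives $\int\de_\pm|\xi|\,d\xi\le(2j_\pm E_\pm)^{1/2}$, which is the required bound for $\de_\pm$.

Drop the index $\pm$, fix a line with $a>0$, and let $\varphi(s)$ be the integral in the definition of $g$ along this line. At the plate $\varphi\le\de$, and everywhere $\varphi\le a$. As long as $\varphi\le a/4$, the set $\{\bar v:F\ge a\gamma/2\}$ has $\gamma$-measure at least $1/2$. Every disc of radius $1/\sqrt2$ has $\gamma$-measure at most $1/4$. Therefore
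$$
a\rho\le16\int\mathsf c\,d\bar v,\qquad \mathsf c:=F\int F_*\min(1,|v-v_*|^2)\,dv_* .
$$
For such $s$, \eqref{Qd} yields
$$
|\varphi'|\le\int\zeta|Q|\one_{F\le2a\gamma}\,d\bar v\le C\int\zeta\Big(\frac{\mathsf c}N+N\sd\Big)d\bar v .
$$
Stopping when $\varphi$ first reaches $a/4$, we get
$$
g\le4\de+C\int_\ell\int\zeta\Big(\frac{\mathsf c}N+N\sd\Big)d\bar v .
$$
Integrate against $|\xi|\,d\xi dt$. Since $|\xi|\,dtds$ is the area element in $(t',y)$, the claim follows from \eqref{cer}.
\end{proof}

\section{Steady problem: the velocity tail}\label{s4}

In this section we prove Theorem \ref{th1}(i). Put $L=\log(1/\al)$. We write $G=G_b+\mathcal TQ^+(G,G)$, where for $\xi>0$
$$
G_b=j_-M_-\exp\Big(-\frac1\xi\int_{-1}^y\nu_G\Big),\qquad
\mathcal Tg=\frac1\xi\int_{-1}^y\exp\Big(-\frac1\xi\int_z^y\nu_G\Big)g(z,v)\,dz,
$$
and symmetrically for $\xi<0$. For fixed $v$, the norm of $\mathcal T$ on $L^\infty_y$ and on $L^1_y$ is at most $C/\jb\xi$. By \eqref{G},
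\begin{equation}\label{wall}
j_\pm M_\pm=(1+O(\al))e^{\pm\al v_x}\mu .
\end{equation}

\subsection{The upper bound}
We use a barrier, in the spirit of \cite{GPV}. Let
$$
\kappa=\frac{\al^2}{4pL}\le\frac14,\qquad W=\jb v^pe^{\kappa|v|^2},\qquad \phi=e^{\al v_x}+e^{-\al v_x}.
$$
If $|v|\ge1/\al$, then $\al|v|\le\kappa|v|^2+pL$ and $e^{pL}\le|v|^p$. Hence, for all $v$,
\begin{equation}\label{young}
\phi\le2e^{\al|v|}\le2eW .
\end{equation}
Consider $\bar h=2\phi+XW/\jb\xi$ with a constant $X>0$. We have
$$
Q^+(\mu\bar h,\mu\bar h)=\mu\iint b\,\mu_*\bar h'\bar h_*'\,d\si dv_* .
$$
Since $|v'\pm v_*'|=|v\pm v_*|$, we have $\phi'\phi_*'\le4e^{\al(|v|+|v_*|)}$. By \eqref{young}, this term contributes at most $C\mu W$. The other terms of $\bar h'\bar h'_*$ are at most $C(X+X^2)W'W_*'(\jb{v_y'}^{-1}+\jb{v'_{*y}}^{-1})$. For these we use
$$
W'W_*'\le\jb v^{2p}\jb{v_*}^2e^{\kappa(|v|^2+|v_*|^2)},\qquad
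\int\frac{d\si}{\jb{v_y'}}\le\frac{C\log(2+|v-v_*|)}{\jb{v-v_*}}\le C\jb{v_*}^2\frac{\log(2+|v|)}{\jb v}.
$$
Thus there is a constant $C_*$ such that
$$
\mathcal TQ^+(\mu\bar h,\mu\bar h)\le\frac{C_*\mu W}{\jb\xi}\Big\{1+(X+X^2)\jb v^{p-1}\log(2+|v|)\Big\}.
$$
Take $X=2C_*$. As $p<1$, we can choose $N=N(p)$ so large that
\begin{equation}\label{bar}
G_b+\mathcal TQ^+(\mu\bar h,\mu\bar h)\le\mu\bar h\qquad\text{for }|v|>N .
\end{equation}
For $\al$ small, depending on $N$, \eqref{G} gives $G\le2\mu\le\mu\bar h$ on $|v|\le N$.

Define $G_0=G\one_{|v|\le N}$ and
$$
G_{n+1}=G_0+\one_{|v|>N}\{G_b+\mathcal TQ^+(G_n,G_n)\}.
$$
By induction and \eqref{bar}, $0\le G_n\le\min(G,\mu\bar h)$. By \eqref{fast},
$$
\|G-G_{n+1}\|\le C\|\jb\xi^{-1}Q^+(G,G-G_n)\|\le\tfrac12\|G-G_n\|,
$$
provided $N$ was chosen large enough. Hence $G\le\mu\bar h\le C\mu W$, which proves \eqref{up}.

\subsection{The lower bound}
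Now let $\inf b>0$. We use a spreading argument of the type in \cite{PW}, restricted to velocities almost parallel to the plates. Fix $\eta\in(0,1/10)$ and let $\al$ be small depending on $\eta$. Set $h=G/\mu$, $e_k=2^k(2L/\al)^2$, and
$$
\mathcal S_k=\big\{|y|\le2^{-k-1},\ |\xi|\le1,\ \big||v|^2-e_k\big|\le\eta e_0\big\},\qquad h_k=\operatorname*{ess\,inf}_{\mathcal S_k}h .
$$
In $Q^+(G,G)=\mu\iint b\mu_*h'h_*'\,d\si dv_*$ we keep only $|v_*|\le1/2$.

Let $(y,v)\in\mathcal S_0$, and keep the directions with $\si_x\le-(1-\eta)$ and $\si_y\ge\eta$. Then $v_y'\ge1$ and $v'_{*y}\le-1$. From $G\ge G_b$ and \eqref{wall} we get, throughout the slab,
$$
h'h_*'\ge ce^{-\al(v_x'-v_{*x}')}\ge ce^{\al(1-\eta)|v|}.
$$
Applying $\mathcal T$ gives
\begin{equation}\label{h0}
\log h_0\ge2(1-\eta)^2L-C_\eta .
\end{equation}

Next let $(y,v)\in\mathcal S_{k+1}$, and keep the directions with
$$
|v-v_*||\si_y|\le\tfrac12,\qquad |v-v_*||\si\cdot(v+v_*)|\le\tfrac12\eta e_0 .
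$$
These conditions define two bands around great circles, of widths at least $ce_k^{-1/2}$ and $c\eta2^{-k}$. Their intersection has area at least $c\eta2^{-k}e_k^{-1/2}$. On it $|v_y'|,|v_{*y}'|\le1$. Moreover
$$
|v'|^2,\ |v_*'|^2=\tfrac12\{|v|^2+|v_*|^2\pm|v-v_*|\,\si\cdot(v+v_*)\}
$$
are within $\eta e_0$ of $e_k$. Hence $h'h_*'\ge h_k^2$ at all positions $|z|\le2^{-k-1}$. These positions include the interval of radius $2^{-k-2}$ about $y$, so $\mathcal T$ costs at most a further factor $c2^{-k}$. We obtain
$$
h_{k+1}\ge c\eta\,8^{-k}e_0^{-1/2}h_k^2 .
$$
Iterating, and using \eqref{h0} and $\log e_0^{1/2}=L+\log(2L)$,
$$
\log h_k\ge2^k\big(\log h_0-\log e_0^{1/2}-C_\eta\big)\ge2^k(1-5\eta)L=(1-5\eta)\frac{\al^2}{4L}e_k .
$$
Letting $k\to\infty$ and recalling \eqref{up}, we conclude that for small $\al$
$$
(1-5\eta)\frac{\al^2}{2L}\le1-\frac1{\Theta_\al}\le\frac{\al^2}{2pL}.
$$
As $\eta$ and $p$ are arbitrary, this proves \eqref{tail}.\qed

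\section{Unsteady problem: global existence}\label{s5}

This section proves Theorem \ref{th2}(i). For $1\le n\le\infty$ let $\zeta=(1+\rho/n)^{-1}$. We call a mild solution of $\CD F=\zeta Q(F,F)$ and \eqref{bc} \emph{regular} if $H(F_0)<\infty$ and $\zeta\rho$ is bounded on bounded time intervals. By Lemma \ref{app}, a regular solution satisfies Definition \ref{def}(a) with
\begin{equation}\label{pf}
\spp=\int v_y^2F\,dv,\qquad \sff=\sum_\pm\mp\de_{y=\pm1}\int v_y^2F(t,\pm1,v)\,dv,
\end{equation}
and it obeys
\begin{equation}\label{H}
H(F(t))+\int_0^t\Big(D_\zeta+\frac E2\Big)ds\le H(F_0)+\al^2J(t).
\end{equation}

\begin{lemma}\label{apr}
Let $\al$ be small and $A_0=C(1+H(F_0))$ with $C$ large. Every regular solution satisfies $\Pi(t)\le A_0+7J(t)$. Moreover, for every $k\ge0$,
\begin{equation}\label{sing}
\sum_\pm\int_0^tj_\pm\one_{j_\pm>k}\,ds\le\frac{J(t)}2+A_0+C\sum_\pm\sum_{i=1}^{\lceil t\rceil}\big\|F(t_i)\one_{F(t_i)\ge kM_\pm/2}\big\|,
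\end{equation}
where $t_i=\min(i,t)$.
\end{lemma}

\begin{proof}
The incoming particles contribute $\sqrt{\pi/2}\,j$ to the total force $|\sff|$. By \eqref{var} with $\varphi=|v_y|$, the outgoing ones contribute at most $E+j\log(1+\sqrt{2\pi e})$. So the total force is at most $E+3j$. Testing the momentum equation with $y$ gives
$$
\Pi(t)\le2\int_0^t(E+3j)\,ds+H(F_0)+H(F(t))+C .
$$
The first claim follows from \eqref{H} when $\al\le1/2$.

Apply Lemma \ref{beam} on $I=[t_{i-1},t_i]$ to the lower plate and to $\xi\in[1,2]$. These lines remain in the slab up to time $t_i$. Suppose $j_->k$ at the foot of the line. If $g_-\le a_-/4$, then at time $t_i$ the set $\{F\ge a_-\gamma_-/2\}$ has $\gamma_-$-measure at least $1/2$. Hence in every case
$$
a_-\le4g_-+4\int F\one_{F\ge kM_-/2}\,d\bar v,
$$
the integral being taken at the end of the line. Integrate against $\xi\,d\xi dt$, treat the upper plate in the same way, and sum over $i$. This bounds the left side of \eqref{sing} by the last term there plus
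$$
C\int_0^t\Big\{\frac{\CB+j}N+N(D_\zeta+E)\Big\}ds\le C\Big(\frac1N+N\al^2\Big)J(t)+CN(1+H(F_0)),
$$
where we used \eqref{B2}, \eqref{H} and the first claim. Choose $N$ large and then $\al$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}(i)]
Taking $k=0$ in \eqref{sing} gives $J(t)\le2A_0+C(1+t)$. With $n=\infty$ this proves the second assertion. The existence proof has three steps.

\medskip
\noindent\underline{\it Step 1. The interior.} For finite $n$, the map $F\mapsto\zeta Q(F,F)+n\nu_0F$ is globally Lipschitz from the positive cone of $L^1$ to itself. Picard iteration gives a global regular solution $F^n$ with datum $F_0$. By Lemma \ref{apr} and \eqref{H}, the quantities $H$, $\int D_\zeta$, $\int E$, $J$ and $\Pi$ are bounded on bounded time intervals, uniformly in $n$.

We apply the DiPerna-Lions stability theorem \cite{DL89,DL91}, which is local in $(t,y)$; cf.\ \cite{Mi}. It says that, under these bounds and along a subsequence, $F^n(t)\rightharpoonup F(t)$ in $L^1$ for each $t$ and $\rho^n\to\rho$ in $L^1((0,T)\times\Omega)$. The limit solves $\CD F=Q(F,F)$ along almost every characteristic inside the slab, and $\int_0^tD\le\liminf\int_0^tD^n_\zeta$.

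\medskip
\noindent\underline{\it Step 2. The plates.} We follow Mischler \cite{Mi}. Put $\beta_k^n=\min(F^n,k)$. By \eqref{Qd},
$$
|\CD\beta_k^n|\le CN\rho^n\beta_k^n+\frac C{\log N}\zeta^n\sd^n,
$$
so $\CD\beta_k^n$ is uniformly integrable on bounded sets. Along a further subsequence, $\beta_k^n$, $\CD\beta_k^n$ and the traces of $\beta_k^n$ converge weakly to $\beta_k$, $\CD\beta_k$ and the traces of $\beta_k$. Also $\beta_k\uparrow F$ as $k\to\infty$.

Let $\bar\sd$ be the absolutely continuous part of a weak-$*$ limit of $\zeta^n\sd^n$. Taking $N=2$ we find $|\CD\log(1+\beta_k)|\le C(\rho+\bar\sd)$, uniformly in $k$. So $\beta_k\to F$ uniformly on almost every closed characteristic segment. Thus $F$ is absolutely continuous on these segments, the gain and loss terms are integrable on them, and the traces of $\beta_k$ increase to those of $F$. Together with the entropy bound this also gives $F\in C([0,\infty);L^1)$.

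By the biting lemma \cite{BC}, along a subsequence there are sets $Z_l\subset(0,T)$, increasing to a set of full measure, such that $j^n_\pm$ converges weakly in each $L^1(Z_l)$. For $N\ge e^2$ the outgoing traces satisfy
$$
F^n\le Nj_\pm^nM_\pm+\frac2{\log N}\Big(F^n\log\frac{F^n}{j_\pm^nM_\pm}-F^n+j^n_\pm M_\pm\Big).
$$
By the bound on $\int E$, all traces are therefore weakly compact in $L^1(Z_l\times\R^3;|v_y|dvdt)$. Their weak limits are the limits of their truncations, that is, the traces of $F$. Hence $F$ satisfies \eqref{bc} and $J\le\liminf J^n$. By convexity, $\int_0^tE\le\liminf\int_0^tE^n$.

\medskip
\noindent\underline{\it Step 3. The estimates.} Since $M_\pm\le1$, we have $M_\pm\min(j^n_\pm,k)\le\beta_k^n$ on the incoming boundary. So $\limsup_n\int_0^t\min(j_\pm^n,k)\le\int_0^tj_\pm$. The last term in \eqref{sing} tends to zero as $k\to\infty$, uniformly in $n$, by the entropy bound. Consequently
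$$
\limsup_nJ^n(t)\le2J(t)+2A_0 .
$$
Let $\spp$ and $\sff$ be weak-$*$ limits of the measures \eqref{pf}. Then Definition \ref{def}(a) holds, and \eqref{dis} follows from \eqref{H} and Lemma \ref{apr} by lower semicontinuity.
\end{proof}

\section{Unsteady problem: stability in $L^1$}\label{s6}

In this section $F$ is a dissipative solution and $f=F-G$. Our aim is the following result.

\begin{proposition}\label{stab}
There are $\la,C>0$, and for each $\Lambda\ge1$ a number $\ep(\Lambda)>0$, with the following property. Suppose that $t_0\ge1$, $\|f(t_0)\|\le\ep(\Lambda)$ and
$$
\Pi((t_0-1,t_0+r))\le\Lambda e^r\qquad\text{for all }r\ge0 .
$$
Then $\|f(t)\|\le Ce^{-\la(t-t_0)}\|f(t_0)\|$ for $t\ge t_0$.
\end{proposition}

\subsection{The linearized problem}
Let $U(t)$ be the solution operator on $L^1$ of $\CD g+\nu_Gg=Kg$ with diffuse reflection. It conserves mass and has norm at most $e^{Ct}$. Let $U_0(t)$ be the solution operator without $K$; its norm is at most $e^{-\nu_0t/2}$. We transfer the decay \eqref{loc} to $L^1$ by a factorization in the spirit of \cite{GMM}.

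\begin{lemma}\label{lin}
Let $\la_1=\min(\la_0,\nu_0/4)$. There is $G_\infty$ with $\|G_\infty\|\le C$ such that
$$
\|U(t)g-\tfrac12[g]G_\infty\|\le Ce^{-\la_1t}\|g\|\qquad\text{for all }g\in L^1 .
$$
\end{lemma}

\begin{proof}
\underline{\it Step 1. Bounded data.} We claim that
\begin{equation}\label{linb}
\|U(t)g\|\le Ce^{-\la_0t}\|w_qg\|_{L^\infty}\qquad\text{if }[g]=0 .
\end{equation}
As $g$ is the difference of the two functions $g^\pm-\frac12[g^\pm]G$, we may assume that $G+\ep g\ge0$ for small $\ep>0$. Write the solution \eqref{loc} with this datum as $G+\ep g_\ep$. Then $g_\ep$ solves the linearized problem with the source $\ep Q(g_\ep,g_\ep)$, which is $O(\ep)$ in $L^1$. Letting $\ep\to0$ gives \eqref{linb}.

\medskip
\noindent\underline{\it Step 2. Two collisions.} Let $\|g\|\le1$ and $R(t)=\int_0^tU_0(t-s)KU_0(s)g\,ds$, so that $\|R(t)\|\le Cte^{-\nu_0t/2}$. Fix $T$. We claim that, up to an arbitrarily small error in $L^1((0,T)\times\Omega\times\R^3)$, the function $KR$ is bounded and has bounded support in $v$, uniformly in $g$ and $\al$.

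By Lemma \ref{L2}, the part of $R^w$ emitted when $\jmath_{|R|}>N$ has norm at most $C_T/N$. The rest of $R^w$ is bounded by $N(M_++M_-)$. Next,
$$
|R^i(t,y,v)|\le\int_0^t(K^\sharp|U_0g|)(t-s,y-s\xi,v)\,ds,
$$
with the integrand extended by zero outside $\Omega$. The part $s<\de$ has norm at most $C_T\de$. A flight lasts at most $\min(T,2/|\xi|)$, so by \eqref{fast} the gain term produced by velocities $|u|>N$ contributes at most $C_T\log N/N$. By Lemma \ref{ker} and \eqref{G} we may then also discard large $v$. By \eqref{mar} and the substitution $z=y-s\xi$, what remains has density at most $C\int_\de^Tds/s$.

Thus, up to a small error, $R$ has bounded support in $v$ and $\rho_{|R|}$ is bounded. For bounded $u$, Lemma \ref{ker} allows us to replace the kernel of $K$ by a bounded kernel with bounded support, with a uniformly small error in $L^1_v$. This proves the claim. The last argument applies to $Q(G,G)$ as well.

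\medskip
\noindent\underline{\it Step 3. Conclusion.} Suppose also that $[g]=0$. Put $V=U_0g+R$ and $a(t)=[V(t)]/2$. Then $a(0)=0$ and $2a'=-[KR]$. Since $(\CD+\nu_G-K)V=-KR$ and $(\CD+\nu_G-K)G=-Q(G,G)$,
$$
U(t)g=V-aG+\int_0^tU(t-s)\Sigma(s)\,ds,\qquad \Sigma=KR+a'G-aQ(G,G).
$$
Here $[\Sigma]=0$ and $\|\Sigma(s)\|\le C(1+s)e^{-\nu_0s/2}$. By Step 2 we can write $\Sigma=\Sigma_1+\Sigma_2$ with
$$
\|w_q\Sigma_1(s)\|_{L^\infty}\le C\one_{s\le C},\qquad \int_0^\infty e^{\la_1s}\|\Sigma_2(s)\|\,ds\le\frac12,\qquad[\Sigma_1]=[\Sigma_2]=0 .
$$
The last condition is arranged by subtracting $\frac12[\Sigma_i]G$ from $\Sigma_i$. Let $X(t)$ be the supremum of $e^{\la_1s}\|U(s)g\|$ over $s\le t$ and over all such $g$. By \eqref{linb}, $X(t)\le C+X(t)/2$. This proves the lemma when $[g]=0$.

Finally, $U(s)G-G$ has zero mass for $0\le s\le1$. Hence $U(t)G$ converges at the rate $\la_1$ to a limit $G_\infty$, and the general case follows.
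\end{proof}

\subsection{The quadratic terms}
We begin with a weak-strong estimate of the kind introduced by Lions \cite{Li}.

\begin{lemma}\label{lip}
The function $f^-$ is a subsolution with $\nu=0$ and source $K^\sharp|f|$. In particular $\|f(t)\|\le e^{C(t-s)}\|f(s)\|$ for $t\ge s\ge0$.
\end{lemma}

\begin{proof}
Since $F\ge G-f^-\ge0$, we have $Q^+(F,F)\ge Q^+(G,G)-2Q^+(G,f^-)$. On $\{f<0\}$ we also have $\rho F-\rho_GG\le\rho_{|f|}G$. So $\CD f^-\le K^\sharp|f|$. Now use \eqref{green} and $\|f\|=2\|f^-\|$, which holds because $[f]=0$.
\end{proof}

Fix $T\ge1$ and $I=[t_0,t_0+T]$ with $t_0\ge1$. Set
$$
\ep=\|f(t_0)\|,\qquad P=e+\Pi(I^*),\qquad \varpi=\ep\log P,
$$
and assume $0<\varpi\le1$. Then $\|f\|\le C_T\ep$ on $I$. Let $\tau(t,y,\xi)$ be the integral of $\rho_{|f|}$ over the part in $I\times\Omega$ of the line of slope $\xi$ through $(t,y)$. The next lemma says that $\tau$ is small for most particles scattered out of $f$.

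\begin{lemma}\label{key}
We have
$$
\mathcal K:=\int_I\iint|f(t,y,u)|\int_\R\bar\Fk(u,\xi)\min\{1,\tau(t,y,\xi)\}\,d\xi\,dudydt\le C_T\ep\varpi^{1/2}.
$$
\end{lemma}

\begin{proof}
Let $\eta,\de\in(0,1]$. Write $\tau=\tau'+\tau''$, where $\tau'$ is the integral over the segment $\ell$ on which $|s|\le\de/\jb\xi$. With $z=s\xi$ we have $d\xi/\jb\xi=dz/\sqrt{s^2+z^2}$. Hence, at every point $(t,y,u)$,
$$
\int\bar\Fk\,\tau''\,d\xi\le2\sup_I\|f\|\int_{-T}^T\frac{ds}{\max(|s|,\de)}\le C_T\ep(1+|\log\de|).
$$
The slopes with $|\xi-u_y|<\eta$ contribute at most $C_T\ep\eta$ to $\mathcal K$.

For the other slopes we apply Lemma \ref{depth} with $a=u_y$. The function $\Phi$ differs by at most $C_T\ep$ from a Lipschitz function of $y$ alone, and $y$ varies by at most $2\de$ on $\ell$. Since $\rho_{|f|}\le\rho+2$,
$$
\tau'\le\frac{C_T(\ep+\de)}\eta+\frac1{\eta^2}\int_\ell\int F(t+s,y+s\xi,v_*)(v_{*y}-u_y)^2\,dv_*ds .
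$$
When integrating the last term, we use $|f|\le F+G$ and $\bar\Fk\le2/\jb\xi$. For fixed $s$ and $\xi$, the integral over $(t,y,u,v_*)$ is at most $C_TP$. This follows from \eqref{B1} for $F$ and from \eqref{G} for $G$. The remaining integral is $\int\jb\xi^{-1}(2\de/\jb\xi)\,d\xi\le C\de$. Altogether,
$$
\mathcal K\le C_T\ep\Big\{\eta+\frac{\ep+\de}\eta+\ep(1+|\log\de|)\Big\}+\frac{C_T\de P}{\eta^2}.
$$
Choose $\eta=\ep^{1/2}$ and $\de=\ep^3/P$. This gives $\mathcal K\le C_T\ep(\ep^{1/2}+\varpi)$, and $\ep\le\varpi\le1$.
\end{proof}

With $\nu=\nu_0\rho$, the perturbation satisfies $\CD f+\nu f=Kf+Q^+(f,f)$ along almost every characteristic. Define $R$ by the first of the following problems, and put $S=f-R$:
\begin{equation}\label{RS}
\CD R+\nu R=Kf,\quad R(t_0)=0;\qquad\quad \CD S+\nu S=Q^+(f,f),\quad S(t_0)=f(t_0).
\end{equation}
Both functions have integrable traces and satisfy the diffuse reflection condition.

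\begin{lemma}\label{err}
The function $\mathcal E(t)=\int_\Omega(\rho_{|R|}+\rho_{f^-})\rho_{|f|}\,dy$ satisfies $\int_I\mathcal E\,dt\le C_T\ep\varpi^{1/4}$.
\end{lemma}

\begin{proof}
Since $\rho_{|f|}\le\nu/\nu_0+2$, on any segment $[0,s_1]$ of a line in $I\times\Omega$ we have
\begin{equation}\label{att}
\int_0^{s_1}\rho_{|f|}\exp\Big(-\int_0^s\nu\Big)ds\le\min(\tau,\nu_0^{-1}+2T)\le C_T\min(1,\tau).
\end{equation}
By Duhamel's formula and \eqref{mar}, the contribution of $R^i$ is therefore at most $C_T\mathcal K$.

The part of $R^w$ emitted when $\jmath_{|R|}\le\ep^{1/2}$ has density at most $C\ep^{1/2}$. By Lemma \ref{L2}, the total mass emitted at the other times is at most $C_T\ep^{3/2}$, and we apply \eqref{att} to it. So $R^w$ contributes at most $C_T\ep^{3/2}$.

For $f^-$, let $d\ell$ be the measure on lines of slope $\xi$ for which $d\ell\,ds=dtdy$. Lemma \ref{lip} and \eqref{flux} give
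$$
\iint\sup_\ell f^-\,d\ell dv\le\|f^-(t_0)\|+\int_I\big(\jmath_{f^-}+\|K^\sharp|f|\|\big)dt\le C_T\ep .
$$
Thus the lines with $\tau\le\varpi^{1/4}$ contribute at most $C_T\ep\varpi^{1/4}$. On the other lines we use $f^-\le G$ and $\int G\,d\bar v\le C\psi_1(\xi)$. They contribute at most $C\varpi^{-1/4}\mathcal K$. Lemma \ref{key} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{stab}]
By \eqref{RS}, $S^-$ is a subsolution with source $2Q^+(f^+,f^-)$, whose norm is at most $2\nu_0\mathcal E$. We have $\nu\ge\nu_G-\nu_0\rho_{f^-}$ and $S^-\le|f|+|R|$. So \eqref{green} gives, in the sense of distributions,
$$
\frac d{dt}[S^-]+[\nu_GS^-]\le3\nu_0\mathcal E .
$$
Next, $\frac d{dt}[R]=[\nu_Gf]-[\nu R]$. Conservation of mass gives $[S]=-[R]$, whence
$$
\frac d{dt}[S]+[\nu_GS]=\nu_0\int\rho_f\rho_R\,dy\le\nu_0\mathcal E .
$$
Since $|S|=S+2S^-$, we conclude that for $t\in I$
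\begin{equation}\label{S}
\|S(t)\|\le e^{-\nu_0(t-t_0)/2}\ep+7\nu_0\int_I\mathcal E\,ds .
\end{equation}

The equation for $R$ can be written as $\CD R+\nu_GR-KR=KS-\nu_0\rho_fR$. By Lemma \ref{lin},
$$
\|R(t)-\tfrac12[R(t)]G_\infty\|\le C\int_{t_0}^te^{-\la_1(t-s)}(\|S\|+\mathcal E)\,ds,
$$
and $|[R]|\le\|S\|$. Together with \eqref{S} and Lemma \ref{err}, this yields
$$
\|f(t_0+T)\|\le\big(Ce^{-\la_1T}+C_T\varpi^{1/4}\big)\ep .
$$
Fix $T$, and then $\varpi_0\in(0,1]$, so that the factor on the right is at most $1/2$ when $\varpi\le\varpi_0$.

Finally, choose $\ep(\Lambda)$ such that
$$
2^{-k}\ep(\Lambda)\log\big(e+\Lambda e^{(k+1)T+1}\big)\le\varpi_0\qquad\text{for all }k\ge0 .
$$
By induction, $\|f(t_0+kT)\|\le2^{-k}\|f(t_0)\|$. Lemma \ref{lip} covers the intermediate times, and the proposition holds with $\la=T^{-1}\log2$.
\end{proof}

\section{Unsteady problem: large data and uniqueness}\label{s7}

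It remains to show that every dissipative solution reaches the situation of Proposition \ref{stab}. For $0<\al\le\beta\le1/2$ we introduce the measure on $(0,\infty)$
$$
d\CZ=\{\beta^{-2}(D+E)+\CB+j\}\,dt+d\Pi .
$$
By \eqref{dis} and \eqref{B2},
\begin{equation}\label{Z}
\CZ((0,t))\le C_{A,\beta}+C_0J(t),
\end{equation}
where $C_0\ge1$ is independent of $A$ and $\beta$.

\begin{lemma}\label{sel}
There is a time $t_*$ with $1/\beta\le t_*\le C_{A,\beta}$ such that
\begin{equation}\label{good}
\int_0^\infty e^{-|t-t_*|}\,d\CZ(t)<6C_0\,m,\qquad m:=\int_{t_*}^{t_*+1}j\,dt .
\end{equation}
\end{lemma}

\begin{proof}
If $J(t)\le N$, then $H\le A+N$ on $[0,t]$. Hence $\iint v_y^2F\ge c_{A,N}$ there, and $c_{A,N}t\le\Pi(t)\le A+14N$. So $J(t)\to\infty$ at a speed depending only on $A$. It follows that $X_\de=\int_0^\infty e^{-\de t}j\,dt$ tends to infinity as $\de\to0$, again at a speed depending only on $A$.

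Suppose that \eqref{good} fails for all $t_*\in[1/\beta,t_1]$. Multiply the reverse inequality by $e^{-\de t_*}$, with $\de\le1/2$, and integrate. Since $\int_\R e^{-\de t_*-|t-t_*|}dt_*\le3e^{-\de t}$, \eqref{Z} gives
$$
6C_0\int_{1+1/\beta}^{t_1}e^{-\de t}j\,dt\le3C_{A,\beta}+3C_0X_\de .
$$
Therefore $X_\de\le C_{A,\beta}+2\int_{t_1}^\infty e^{-\de t}j\,dt$. In view of $J(t)\le A(1+t)$, this is false if $\de$ is small and then $t_1$ is large, both depending only on $A$ and $\beta$.
\end{proof}

\begin{lemma}\label{near}
For each $\ep>0$ there is $\beta\in(0,1/2]$ with the following property. If $\al\le\beta$, $F$ is dissipative with any constant, and \eqref{good} holds at some $t_*\ge1/\beta$, then
$$
m\le1\qquad\text{and}\qquad\int_{t_*}^{t_*+1}\|F(t)-\mu\|\,dt\le\ep .
$$
\end{lemma}

\begin{proof}
Consider a sequence of such solutions with $\beta\to0$. We omit the index and translate time so that $t_*=0$. On every bounded interval $I$, \eqref{good} gives
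\begin{equation}\label{small}
\int_I(D+E)\,dt=O(\beta^2m),\qquad \Pi(I)+\int_I(\CB+j)\,dt=O(m).
\end{equation}
Put $r=\sqrt{\pi/2}\,m>0$ and $h=F/(r\mu)$. We show that $r\to1$ and that $h\to1$ locally in measure. As $F$ and $\mu$ have the same mass, this implies the lemma.

\medskip
\noindent\underline{\it Step 1. The flux is almost constant.} A line of slope $\xi$ joins $(t,-1)$ to $(t+2/\xi,1)$. By Lemma \ref{beam} with $N=1/\beta$, the functions $g_\pm$ and $\de_\pm$ associated with these complete lines are $o(m)$ in $L^1_{loc}(\R\times\{\xi\neq0\})$.

At the upper end of such a line, $a_--g_-\le\int F\,d\bar v\le a_++\de_+$. At the lower end the same holds with the two plates exchanged. Thus $|a_+-a_-|\le g_++g_-+\de_++\de_-$, and so
$$
\int_I\int_{\eta\le|s|\le1/\eta}|j_-(t)-j_+(t+s)|\,dsdt=o(m)\qquad\text{for each }\eta>0 .
$$
The range $|s|<\eta$ contributes $O(\eta m)$. Hence $\int_I\int_I|j_-(t)-j_+(t')|\,dtdt'=o(m)$. Since $\int_0^1j\,dt=m$, we obtain $j_\pm/m\to1/2$ in $L^1_{loc}$.

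\medskip
\noindent\underline{\it Step 2. Convergence along most lines.} Let $\gamma$ be the standard Gaussian density on $\R^2$. For a complete line, let $\Gamma$ be the supremum along it of $\int\min(1,|h-1|)\gamma\,d\bar v$. The expression $\min(|F-\phi|,\phi)$ is $1$-Lipschitz in $\phi$, so
$$
\frac m2e^{-\xi^2/2}\,\Gamma\le g_-+\int|r\mu-j_-M_-|\,d\bar v .
$$
By Step 1 and $\al\to0$, we get $\Gamma\to0$ in $L^1_{loc}$ on the set of lines with $\xi\ne0$. In particular $h\to1$ locally in measure. Since $\int_0^1[h\mu]\,dt=2/r$, Fatou's lemma gives $\limsup r\le1$. Thus $m$ and $\Pi(I)$ are bounded.

\medskip
\noindent\underline{\it Step 3. Convergence where the mass is.} The density could still concentrate on a small set. We claim that nevertheless
\begin{equation}\label{seen}
\int_0^1\int_\Omega\rho(t,y)\int\min(1,|h(t,y,v)-1|)\,\mu(v)\,dv\,dydt\to0 .
\end{equation}
Let $\tau_F(t,y,\xi)$ be the integral of $\rho$ over the complete line of slope $\xi$ through $(t,y)$. Consider the measure $F(t,y,u)e^{-\xi^2/2}\,dtdydud\xi$, with $0<t<1$. Outside a set of measure $O(\eta)$ we have $\eta\le|\xi|\le1/\eta$ and $|\xi-u_y|\ge\eta$. There the integral of $\tau_F$ is at most $C_\eta$. This follows from Lemma \ref{depth} with $a=u_y$, from $|\Delta_\ell\Phi|\le2$, and from \eqref{B1}. Separating the lines with $\tau_F>N$, we bound the left side of \eqref{seen} by
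$$
C\eta+\frac{C_\eta}N+N\int_{\eta\le|\xi|\le1/\eta}\int\Gamma\,d\ell\,d\xi,
$$
where $\ell$ runs over the lines meeting $(0,1)\times\Omega$. The last term tends to zero by Step 2. Letting $N\to\infty$ and then $\eta\to0$ proves \eqref{seen}.

\medskip
\noindent\underline{\it Step 4. The value of $r$.} Consider the probability measure
$$
d\mathbb P=\frac1{2\nu_0}\,b\,F(t,y,v)\mu(v_*)\,d\si dv_*dvdydt,\qquad0<t<1 .
$$
By \eqref{seen}, $h_*\to1$ in probability. On $\{h_*\ge1/2\}$ the density of $\mathbb P$ is at most $Cr^{-1}bFF_*$. So \eqref{cer} and \eqref{small} give
$$
\limsup\mathbb P(|v-v_*|\ge N)\le CN^{-2},
$$
and $v$ is tight. For bounded $v$, Lemma \ref{ker} shows that the conditional laws of $v'$ and $v'_*$ given $(t,y,v)$ are uniformly absolutely continuous with respect to $\mu\,dv$. Hence \eqref{seen} implies that $h'\to1$ and $h_*'\to1$ in probability.

Finally, the ratio $X=F'F_*'/(FF_*)=h'h_*'/(hh_*)$ satisfies
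$$
\int_{h_*\ge1/2}(X-1)\log X\,d\mathbb P\le\frac Cr\int_0^1D\,dt\to0 .
$$
So $X\to1$, and therefore $h\to1$, in probability. For every $\eta>0$ this gives
$$
2=\int_0^1[F\one_{h\le1+\eta}]\,dt+o(1)\le2(1+\eta)r+o(1).
$$
Thus $r\to1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}(ii)]
Let $\Lambda=6eC_0$, and take $\beta$ from Lemma \ref{near} with $\ep=\ep(\Lambda)/2$. Choose $\al_1\le\beta$ so small that all earlier restrictions on $\al$ hold and $\|G-\mu\|\le\ep(\Lambda)/2$. These choices do not depend on $A$.

Let $t_*$ be given by Lemma \ref{sel}. By Lemma \ref{near} there is $t_0\in[t_*,t_*+1]$ with $\|f(t_0)\|\le\ep(\Lambda)$. By \eqref{good} and $m\le1$,
$$
\Pi((t_0-1,t_0+r))\le6C_0e^{r+1}=\Lambda e^r\qquad\text{for }r\ge0 .
$$
Proposition \ref{stab} and Lemma \ref{lip} now give
$$
\|f(t)\|\le Ce^{Ct_0}e^{-\la(t-t_0)}\|f(0)\|\qquad\text{for all }t\ge0 .
$$
Since $t_0\le C_A$, this is \eqref{decay}.
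\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}(ii)]
By Theorem \ref{th2}(i), a steady solution with bounded density and finite $H$ is dissipative. By \eqref{decay} it equals $G$.
\end{proof}

\begin{remark}\label{cold}
A cold gas stays far from $G$ for a long time. Let $F_0$ be supported in $|y|\le1/2$, and let $W(t)=\||v|^2F^n(t)\|$ for the approximations of Section \ref{s5}. Then $W(t)\le W(0)+CJ(t)$. Take a smooth $\chi(y)$ that vanishes for $|y|\le1/2$ and has $\chi(\pm1)=\pm1$. The continuity equation gives $(\int\chi^2\rho\,dy)^{1/2}\le C\int_0^tW^{1/2}$. Testing the momentum equation with $\chi$ then gives
$$
J(t)\le C\int_0^tW+CW(t)^{1/2}\int_0^tW^{1/2}.
$$
By Gronwall's inequality $W(t)\le C_tW(0)$, and the limit $F$ inherits this bound. So, for fixed $t$, $\|F(t)-G\|\to4$ as $W(0)\to0$.
\end{remark}

\section{Appendix}

We justify the balance laws used in Section \ref{s5}.

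\begin{lemma}\label{app}
Every regular solution satisfies Definition \ref{def}(a) with the measures \eqref{pf}, as well as \eqref{H}.
\end{lemma}

\begin{proof}
We work on a bounded time interval, and allow the constants to depend on the solution. Starting from $F_{(0)}=0$, solve
$$
\CD F_{(k+1)}+\nu_0\zeta\rho F_{(k+1)}=\zeta Q^+(F_{(k)},F_{(k)})
$$
with the initial and incoming data of $F$. Since $\zeta\rho$ is bounded, Gronwall's inequality shows that $F_{(k)}\uparrow F$ and that $\||v|^2F_{(k)}\|$ is bounded. Hence $F$, its traces, and the gain and loss terms are integrable with the weight $\jb v^2$. The balance laws for the collision invariants follow, including (a).

Let $\mu_y=\mu(v_x-\al y,v_y,v_z)$ and $h=F/\mu_y$. Define $\Psi_k$ by $\Psi_k(0)=0$ and $\Psi_k'(z)=\max(-k,\min(k,\log z))$. Then $\Psi_k$ is convex and $0\le z\Psi_k'-\Psi_k\le z$. With $l=\Psi_k'(h)$,
$$
\CD\{\mu_y\Psi_k(h)\}=\zeta Q(F,F)\,l-\al v_y(v_x-\al y)\mu_y\{hl-\Psi_k(h)\}.
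$$
Integrate this identity. Since $\sqrt{2\pi}\mu_{\pm1}=M_\pm$, the net outflow is nonnegative by Jensen's inequality, and it tends to $E$ as $k\to\infty$. The collision term is the integral of
$$
\tfrac14\zeta b\,(F'F_*'-FF_*)(l+l_*-l'-l_*').
$$
Where $F'F'_*\ge FF_*$, we have
$$
l+l_*\le\min\{2k,(\log(h'h_*'))^+\}\le2(|l'|+|l_*'|),
$$
and a symmetric bound holds elsewhere. So the integrand is bounded above by
$$
\zeta b\{F'F'_*(|l'|+|l'_*|)+FF_*(|l|+|l_*|)\}.
$$
Since $F|l|\le\mu_y\Psi_k(h)+F+\mu_y$, Gronwall's inequality bounds $\|Fl\|$ uniformly in $k$. Thus $\|F\log h\|$ is bounded, and the majorant above is dominated by an integrable function. Fatou's lemma gives
$$
[F\log h]\Big|_0^t+\int_0^t(D_\zeta+E)\,ds\le-\al\int_0^t[v_y(v_x-\al y)F]\,ds .
$$
Adding the balance law for the collision invariant $\log(\mu_y/\mu)=\al yv_x-\al^2y^2/2$, we obtain
$$
H(F(t))+\int_0^t(D_\zeta+E)\,ds\le H(F_0)+\sum_\pm\int_0^t\int_{v_y\gtrless0}\mp\al(v_x\mp\al)F(s,\pm1,v)|v_y|\,dvds .
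$$
By \eqref{var} with $\varphi=\mp2\al(v_x\mp\al)$, the inner integral is at most $E_\pm/2+\al^2j_\pm$. This proves \eqref{H}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AN97} L. Arkeryd and A. Nouri, Boltzmann asymptotics with diffuse reflection boundary conditions, {\it Monatsh. Math.} {\bf 123} (1997), 285--298.

\bibitem{AN00} L. Arkeryd and A. Nouri, $L^1$ solutions to the stationary Boltzmann equation in a slab, {\it Ann. Fac. Sci. Toulouse Math.} (6) {\bf 9} (2000), 375--413.

\bibitem{BCP} A. Biryuk, W. Craig and V. Panferov, Strong solutions of the Boltzmann equation in one spatial dimension, {\it C. R. Acad. Sci. Paris, Ser. I} {\bf 342} (2006), 843--848.

\bibitem{Bo} J.-M. Bony, Solutions globales born\'ees pour les mod\`eles discrets de l'\'equation de Boltzmann, en dimension 1 d'espace, {\it Journ\'ees \'Equations aux d\'eriv\'ees partielles}, 1987.

\bibitem{BC} J. K. Brooks and R. V. Chacon, Continuity and compactness of measures, {\it Adv. Math.} {\bf 37} (1980), 16--26.

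\bibitem{Cer} C. Cercignani, Global weak solutions of the Boltzmann equation, {\it J. Stat. Phys.} {\bf 118} (2005), 333--342.

\bibitem{CZ} Z. Chang and M. Zhong, Non-isothermal plane Couette flow for the Boltzmann equation in three dimensions, arXiv:2611.08159.

\bibitem{DL89} R. J. DiPerna and P.-L. Lions, On the Cauchy problem for Boltzmann equations: global existence and weak stability, {\it Ann. of Math.} {\bf 130} (1989), 321--366.

\bibitem{DL91} R. J. DiPerna and P.-L. Lions, Global solutions of Boltzmann's equation and the entropy inequality, {\it Arch. Ration. Mech. Anal.} {\bf 114} (1991), 47--55.

\bibitem{DHWZ} R. Duan, F. Huang, Y. Wang and Z. Zhang, Effects of soft interaction and non-isothermal boundary upon long-time dynamics of rarefied gas, {\it Arch. Ration. Mech. Anal.} {\bf 234} (2019), 925--1006.

\bibitem{DLSY} R. Duan, S. Liu, R. M. Strain and A. Yang, The 3D kinetic Couette flow via the Boltzmann equation in the diffusive limit, arXiv:2409.00311.

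\bibitem{DLY} R. Duan, S. Liu and T. Yang, The Boltzmann equation for plane Couette flow, {\it J. Eur. Math. Soc.} {\bf 27} (2025), 1107--1183; arXiv:2107.02458.

\bibitem{EGKM} R. Esposito, Y. Guo, C. Kim and R. Marra, Non-isothermal boundary in the Boltzmann theory and Fourier law, {\it Comm. Math. Phys.} {\bf 323} (2013), 177--239.

\bibitem{ELM} R. Esposito, J. L. Lebowitz and R. Marra, The Navier-Stokes limit of stationary solutions of the nonlinear Boltzmann equation, {\it J. Stat. Phys.} {\bf 78} (1995), 389--412.

\bibitem{GPV} I. M. Gamba, V. Panferov and C. Villani, Upper Maxwellian bounds for the spatially homogeneous Boltzmann equation, {\it Arch. Ration. Mech. Anal.} {\bf 194} (2009), 253--282.

\bibitem{GMM} M. P. Gualdani, S. Mischler and C. Mouhot, Factorization of non-symmetric operators and exponential $H$-theorem, {\it M\'em. Soc. Math. Fr.} {\bf 153} (2017).

\bibitem{Li} P.-L. Lions, Compactness in Boltzmann's equation via Fourier integral operators and applications I, II, {\it J. Math. Kyoto Univ.} {\bf 34} (1994), 391--427, 429--461.

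\bibitem{Mi} S. Mischler, Kinetic equations with Maxwell boundary conditions, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} (4) {\bf 43} (2010), 719--760.

\bibitem{PW} A. Pulvirenti and B. Wennberg, A Maxwellian lower bound for solutions to the Boltzmann equation, {\it Comm. Math. Phys.} {\bf 183} (1997), 145--160.

\bibitem{Wy} D. Wynter, Global well-posedness and large data estimates for the 1D Boltzmann equation, arXiv:2305.07626.

\end{thebibliography}

\end{document}
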